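\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Biaxial escape for Einstein four-manifolds]{Biaxial escape for Einstein four-manifolds:\\ symplectic examples without complex structures}
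\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic four-manifold carrying an Einstein metric of nonnegative scalar curvature is known to be diffeomorphic to a complex surface. We show that this fails in negative scalar curvature. We construct Einstein metrics on infinitely many surface bundles over surfaces, of zero and of nonzero signature, no finite cover of which admits a complex structure with either orientation. The two halves of the Weyl curvature are described in the language of the $Q$-tensors of a nematic liquid crystal. We first build a K\"ahler--Einstein model for the core of a defect, and then glue distant cores of opposite orientations into a product of hyperbolic surfaces. The solutions have no isotropic points, and Euler numbers along the defects exclude complex structures. We also show that the determinant criterion of Wu and LeBrun has no direct counterpart for $\det W^+<0$.
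\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Riemannian metric $g$ is Einstein if $\Ric(g)=\lambda g$ for a constant $\lambda$. On closed four-manifolds, the classical supply of solutions is K\"ahler geometry \cite{Au,Yau}. Many of the obstructions come from Seiberg--Witten theory, which applies equally to K\"ahler and to symplectic manifolds. One is thus led to compare the two classes from the point of view of the Einstein equation. For $\lambda\geq0$ they coincide: a symplectic four-manifold with such a metric is diffeomorphic to a del Pezzo, K3, Enriques, abelian or hyperelliptic surface \cite{CLW,L2}. In particular, the new topological types found in \cite{LS,Oz} are not symplectic. These results leave open the case $\lambda<0$ of the following question.
\begin{itemize}
\item[(Q)] {\sl If a closed four-manifold carries an Einstein metric and an unrelated symplectic form, is it finitely covered by a complex surface?}
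\end{itemize}
Either orientation is allowed here, since a Kodaira fibration remains symplectic and Einstein when its orientation is reversed (compare \cite{Kot}). Our main result, Theorem~\ref{main}, answers (Q) in the negative. A second result, Theorem~\ref{det}, concerns a curvature criterion for the K\"ahler property. We first describe the setting.
\vskip5pt

On an oriented Riemannian four-manifold, the halves $W^\pm$ of the Weyl curvature are traceless symmetric endomorphisms of the rank three bundles $\Lambda^\pm$. Pointwise they are the $Q$-tensors of the Landau--de Gennes theory, and we borrow the language of Dipasquale, Millot and Pisante \cite{DMP}.

\begin{definition}
A point is {\sl isotropic} for $W^\pm$ if $W^\pm$ vanishes there. At any other point, the {\sl signed biaxiality} is
\[
\beta^\pm:=\sqrt6\,\frac{\tr\big((W^\pm)^3\big)}{|W^\pm|^3}=3\sqrt6\,\frac{\det W^\pm}{|W^\pm|^3}\in[-1,1]\,,
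\qquad |W^\pm|^2=\tr\big((W^\pm)^2\big)\,.
\]
The tensor is {\sl negative uniaxial} if $\beta^\pm=-1$ (the largest eigenvalue is double), {\sl positive uniaxial} if $\beta^\pm=1$ (the smallest one is double), and {\sl biaxial} otherwise. In the uniaxial case, the simple eigenline is the {\sl director}.
\end{definition}

We normalize $\lambda=-1$. For a K\"ahler--Einstein metric, $W^+$ then has spectrum $(-\frac23,\frac13,\frac13)$, and its director is spanned by the K\"ahler form. This state plays the role of the vacuum. In \cite{DMP}, biaxiality of minimizers is obtained in two steps. Isotropic points are first excluded in an asymptotic regime, by comparison with a smooth limit. Topological conclusions are then drawn from the Euler numbers, on closed surfaces, of the plane bundle orthogonal to an eigenline. We apply this eigenbundle argument to $W^\pm$ in claim 4) of Theorem~\ref{main}.
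\vskip5pt

Let $\D$ be the unit disc with its metric of curvature $-1$, and let $g_0$ be the product metric on $X:=\D\times\D$. If $\varpi_1,\varpi_2$ are the area forms of the factors, both $W^\pm(g_0)$ are in the vacuum state, with directors $\varpi_1\pm\varpi_2$. We create a defect by branching along the diagonal. For an integer $d\geq3$, set
\[
Y_d:=\big\{(x,y,\xi)\in X\times\mathbb C:\xi^d=x-y\big\}\,,\qquad R:=\{\xi=0\}\,.
\]
Then $Y_d$ is a complex surface with coordinates $(x,\xi)$, and $\pi:Y_d\to X$ is a cyclic branched cover. We write $X_d$ for the orbifold $Y_d/\Z_d$. A tensor on $X_d$ is smooth if its lift to $Y_d$ is smooth. The diagonal action of the isometries of $\D$ and the swap $(x,y)\mapsto(y,x)$ lift to $Y_d$, because a nonvanishing holomorphic function on $X$ has a $d$-th root. Finally, the linearized Einstein operator on symmetric $2$-tensors and its quadratic form are
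\[
P_g:=\nabla^*\nabla-2\mathring{\mathrm{R}}\,,\qquad \cQ_g(h):=\int|\nabla h|^2-2\langle\mathring{\mathrm{R}}h,h\rangle\,,
\]
with the sign convention $\mathring{\mathrm{R}}g=\Ric(g)$. The first theorem describes the core of the defect.

\begin{theorem}\label{core}
For each $d\geq3$ there is a complete K\"ahler metric $g_d$ on $Y_d$ with $\Ric(g_d)=-g_d$, invariant under all the lifts above, such that:
\begin{enumerate}
\item $|\nabla^j(g_d-g_0)|_{g_0}\leq C_je^{-\dist(x,y)}$ where $\dist(x,y)\geq1$, for every $j\geq0$;
\item $W^-(g_d)$ has no isotropic points, and along $R$ it is negative uniaxial, with director the anti-self-dual part of the tangent plane of $R$;
\item for every torsion-free cocompact Fuchsian group $\Gamma$ there is $c>0$ such that $\cQ_{g_d}(h)\geq c\|h\|^2_{L^2}$ for all compactly supported $h$ on $\Gamma\bs X_d$.
\end{enumerate}
\end{theorem}

The metric comes from an ansatz of Calabi type and a shooting argument. Claim (3) is the delicate one. We use Koiso's identities \cite{Koi} to turn it into a vanishing statement in $L^2$ Dolbeault cohomology.
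\vskip5pt

Now let $F$ be a closed oriented hyperbolic surface with an orientation-reversing isometric involution $\tau$ without fixed points. The product $F\times F$ contains the disjoint surfaces
\[
D^+:=\{y=x\}\,,\qquad D^-:=\{y=\tau x\}\,,
\]
which are exchanged by the orientation-reversing isometry $\mathrm{id}\times\tau$. We let $(F\times F)_{m,n}$ be the orbifold modelled on $X_m$ near $D^+$, and on $X_n$ near $D^-$ through $\mathrm{id}\times\tau$. Thus $D^+$ is a defect for $W^-$, and $D^-$ is a defect for $W^+$. The asymptotic regime is the one in which the defects have wide disjoint tubular neighborhoods.

\begin{theorem}\label{glue}
There is a sequence of such pairs $(F_k,\tau)$, with genus tending to infinity, with the following property. Given $m,n\geq3$, for $k$ large the orbifold $(F_k\times F_k)_{m,n}$ carries a metric $g^k$ with $\Ric(g^k)=-g^k$ and $|W^\pm(g^k)|\geq c$, where $c>0$ does not depend on $k$.
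\end{theorem}

Branched covers of $F\times F$ along graphs of holomorphic maps are the examples of Atiyah and Kodaira \cite{At,Kod}. Gluing an Einstein model along a branch locus with a wide collar is the method of Fine and Premoselli \cite{FP}, who applied it to the real hyperbolic covers of Gromov and Thurston \cite{GT}. The idea of keeping the size of the branch locus bounded, so that $L^2$ estimates suffice, is due to Hamenst\"adt and J\"ackel \cite{HJ}. A K\"ahler version for ball quotients is in \cite{GH}. Our background has rank two and is not rigid, so that $P_{g_0}$ has a kernel. We remove it by means of a triangle group, and obtain uniform estimates from Selberg's bound.
\vskip5pt

Passing to manifold covers, we arrive at the main result.

\begin{theorem}\label{main}
Let $m,n\geq3$. There are closed connected oriented four-manifolds $M_k$ with $\chi(M_k)\to\infty$, carrying metrics with $\Ric=-g$, such that:
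\begin{itemize}
\item[1)] $M_k$ is a surface bundle over a surface, and it is symplectic for both orientations;
\item[2)] the signature of $M_k$ has the sign of $m-n$;
\item[3)] no finite cover of $M_k$ admits a complex structure, with either orientation;
\item[4)] $W^+$ and $W^-$ have no isotropic points, and each of $\beta^+$ and $\beta^-$ takes every value in $[-1,1]$.
\end{itemize}
\end{theorem}

A symplectic form determines a unit section of $\Lambda^+$ up to homotopy, and its first Chern class is the Euler class of the orthogonal plane bundle. One way to picture claim 3) is that the director $\varpi_1+\varpi_2$ can escape in two opposite directions at $D^-$. The two projections of $F\times F$ give symplectic forms whose Euler numbers agree over $D^+$ and are opposite over $D^-$, and this cannot happen on a minimal surface of general type. Canonical classes were compared in a similar way by LeBrun \cite{L1} and Smith \cite{Sm}.

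Apart from locally K\"ahler metrics, the closed Einstein four-manifolds with $\lambda<0$ that we know from the literature are the real hyperbolic ones, their Dehn fillings \cite{And,Bam}, and the covers in \cite{FP,HJ}. All of these have signature zero. Martelli \cite{Ma} has described a hyperbolic manifold as a complement of Lagrangian tori in a product of surfaces. Together with \cite{And}, this suggests another approach to (Q), through Luttinger surgery. We have not seen it carried out, and it would be confined to signature zero.
\vskip5pt

Our last result concerns the sign of $\beta^+$. Wu \cite{Wu} and LeBrun \cite{L3} proved that a closed Einstein four-manifold with $\det W^+>0$ is conformally K\"ahler up to a double cover. Catino and Dameno \cite{CD} weakened the hypothesis to $W^+\neq0$ and $\beta^+>-1$. K\"ahler--Einstein metrics with $\lambda<0$ have $\det W^+<0$, and one may ask whether this characterizes them. Li and Zhang \cite{LZ} showed that, if $\lambda=-1$ and the middle eigenvalue of $W^+$ is at least $\frac13$ everywhere, then the metric is K\"ahler up to a double cover. It turns out that no open pointwise condition on $W^+$ can replace theirs.

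\begin{theorem}\label{det}
For every $\varepsilon>0$ there is a closed oriented four-manifold with $\Ric=-g$ on which the spectrum of $W^+$ is everywhere within $\varepsilon$ of $(-\frac23,\frac13,\frac13)$, while $W^+$ is biaxial on a dense open set. In particular, $g$ is nowhere conformal to a K\"ahler metric compatible with the orientation.
\end{theorem}

The examples are highly ramified base changes of a Kodaira fibration, with reversed orientation. The estimate is a variant of Fine's adiabatic limit \cite{Fi}.

\begin{remark}
All our manifolds are aspherical, so we make no claim about the simply connected versions of the two questions. The symplectic forms in Theorem~\ref{main} are not asserted to be compatible with the metric, and the Goldberg conjecture is not affected. The metrics of Theorem~\ref{det}, unlike those of Theorem~\ref{main}, are K\"ahler for the other orientation.
\end{remark}

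\section{The core of a defect: a tool box}

This section proves Theorem~\ref{core}, one claim in each subsection. The integer $d\geq3$ is fixed.

\subsection{The invariant K\"ahler--Einstein metric}

On $X$ we set
\[
A:=(1-|x|^2)(1-|y|^2)\,,\quad z:=\frac{|x-y|^2}{A}\,,\quad w:=\log z\,,\quad t:=\frac z{1+z}=\frac{|x-y|^2}{|1-\bar xy|^2}\,.
\]
Then $1+2z=\cosh\dist(x,y)$. The K\"ahler form of $g_0$ is $\omega_0=-2\ddb\log A$, which equals $2\ddb w$ off the diagonal. Evaluating at $(0,\sqrt t)$, one finds that $2i\partial w\wedge\db w$ has trace $2/t$ with respect to $\omega_0$. For a function $\Phi(w)$ with derivative $f$, consider
\begin{equation}\label{ansatz}
\omega:=2\ddb\Phi(w)=f\omega_0+2f'\,i\partial w\wedge\db w\,.
\end{equation}
Its eigenvalues are $f$ and $f+2f'/t$, so $G:=\omega^2/\omega_0^2=f^2+(f^2)'/t$. If $f$ and $G$ are positive, $\omega$ is a K\"ahler form with Ricci form $-\omega_0-\ddb\log G$. Hence it is Einstein with $\lambda=-1$ provided that
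\begin{equation}\label{ode}
(f^2)'=t\,(G-f^2)\,,\qquad G'=2(f-1)G\,.
\end{equation}
To describe the behavior at $R$, we put
\[
r:=z^{1/d}=|\xi|^2A^{-1/d}\,,\qquad f_0:=\frac{d+1}{2d}\,,\qquad H:=d\,r^{d-1}G\,.
\]
Notice that $r$ is smooth on $Y_d$.

\begin{lemma}\label{shoot}
System \eqref{ode} has a solution on the whole line with $f_0<f<1<G$, such that $f$ and $H$ are analytic in $r$ at $r=0$, with $f=f_0$ and $H>0$ there. For $z\geq1$, the functions $f-1$, $G-1$ and all their $w$-derivatives are $O(1/z)$.
\end{lemma}

\begin{proof}
{\it Step 1: local solutions.} In the variable $r$, the system reads $\big((1+r^d)f^2\big)_r=H$ and $rH_r=2d(f-f_0)H$. With $f(0)=f_0$ and $H(0)=a\geq0$, it is equivalent to
\[
H(r)=a\exp\int_0^r2d\,\frac{f(s)-f_0}{s}\,ds\,,\qquad f(r)=\bigg(\frac{f_0^2+\int_0^rH}{1+r^d}\bigg)^{1/2}.
\]
Let $H$ range over the holomorphic functions on $\{|r|<r_0\}$ with $|H-a|\leq1$. Then $|f-f_0|\leq C|r|$, and $f(r)$ is a Lipschitz function of $H$ with constant $C|r|$. For $r_0$ small, locally uniformly in $a$, the first formula therefore defines a contraction. We obtain an analytic solution depending continuously on $a$, which we continue by the regular equation.
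\vskip3pt

\noindent{\it Step 2: shooting.} For $a>0$ the solution starts in the region $\{0<f<1<G\}$. There $f$ increases and $G$ decreases, so the solution exists as long as it stays in the region. It cannot reach the stationary solution $(1,1)$ at a finite value of $w$. It can thus leave only through $\{f=1<G\}$ or through $\{f<1=G\}$, and both crossings are transversal. The two corresponding sets of parameters are open and disjoint.

Suppose $a>d$. In the region we have $f\geq f_0$, hence $H\geq a$. For $r\leq1$ this gives $G\geq a/d>1$, and at $r=1$ it would give $2f^2\geq a>2$. So the first set contains $(d,\infty)$. For $a=0$ the solution is $H=0$, $f=f_0(1+r^d)^{-1/2}$. For small $a>0$ we then have $f<1$ on $[0,1]$ and $G<1$ at $r=1$, so the second set is nonempty as well. As $(0,\infty)$ is connected, some solution never leaves.
\vskip3pt

\noindent{\it Step 3: decay.} For this solution, $E:=G-f^2$ bounds both $G-1$ and $1-f^2$. By \eqref{ode},
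\[
E'=2(f-1)G-tE\leq-tE\,.
\]
Since $(\log(1+z))'=t$, the function $(1+z)E$ is nonincreasing. The bounds on the derivatives follow by differentiating \eqref{ode}.
\end{proof}

\begin{proof}[Construction of $g_d$ and proof of Theorem \ref{core}, claim (1)]
For the solution above we have $\Phi=f_0w+\Psi(r)$, where $\Psi_r=d\cdot(f-f_0)/r$ is analytic at $r=0$. Hence
\begin{equation}\label{smooth}
\omega=f_0\,\pi^*\omega_0+2\ddb\Psi(r)
\end{equation}
is smooth on $Y_d$. Up to smooth positive factors, $\pi^*\omega_0^2$ is $|\xi|^{2d-2}$ times a volume form, while $G$ is $|\xi|^{2-2d}$. So $\omega^2>0$ along $R$. Since $\omega\geq0$ by continuity, it is a K\"ahler form on all of $Y_d$. Its metric $g_d$ is Einstein, and it is invariant because $z$ is.

In the hyperboloid model, $\cosh\dist(x,y)$ is bilinear, so its covariant derivatives are bounded by multiples of itself. The derivatives of $w$ of positive order are therefore bounded where $\dist(x,y)\geq1$. Claim (1) now follows from \eqref{ansatz} and Lemma~\ref{shoot}. Completeness follows because the symmetries act cocompactly on $\{z\leq1\}$.
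\end{proof}

\subsection{Absence of isotropic points}

The symmetries determine $W^-$ along $R$, and they prevent it from vanishing elsewhere.

\begin{proof}[Proof of Theorem \ref{core}, claim (2)]
The surface $R$ is the fixed set of $\Z_d$, so it is totally geodesic. By \eqref{smooth}, its metric is $2f_0$ times the hyperbolic one, with curvature $-d/(d+1)$. Write the unit tangent bivector of $R$ as $(\eta^++\eta^-)/\sqrt2$ with $\eta^\pm\in\Lambda^\pm$. The scalar curvature is $-4$ and $W^+(\eta^+,\eta^+)=-\frac23$, whence
\[
-\frac d{d+1}=-\frac13+\frac12\Big(-\frac23+W^-(\eta^-,\eta^-)\Big)\,,\qquad W^-(\eta^-,\eta^-)=\frac{2(2-d)}{3(d+1)}<0\,.
\]
The isometries $(x,\xi)\mapsto(e^{id\theta}x,e^{i\theta}\xi)$ fix the origin. There they fix $\eta^-$ and rotate its orthogonal plane in $\Lambda^-$ by the angle $(d-1)\theta$. So $W^-$ is negative uniaxial with director $\eta^-$ at the origin, and hence on all of $R$.

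Off $R$, the orbits are hypersurfaces. Let $\nu$ be their unit normal. For a Killing field $K$, the identity $\mathcal L_KW^-=0$ expresses $\nabla_KW^-$ linearly in $W^-$. The derivatives tangent to the orbits are thus locally bounded by $C|W^-|$. Since $W^-$ is divergence-free on an Einstein manifold, the same is true of $(\nabla_\nu W^-)(\nu,\cdot,\cdot,\cdot)$. Contraction with $\nu$ is injective on $\Lambda^-$, so $|\nabla W^-|\leq C|W^-|$ locally. By Gronwall's lemma, the zero set of $W^-$ is open and closed in the connected set $Y_d\setminus R$. It misses a neighborhood of $R$, and so it is empty.
\end{proof}

\subsection{Coercivity of the linearized operator}

We begin with the product metric, either on $\Gamma\bs X$ or on a product of closed hyperbolic surfaces. Decompose $h=h_1+h_2+h'$, where $h_j$ is the traceless part of the restriction of $h$ to the $j$-th factor. This splitting is parallel. Let $\nabla^{(j)}$ be the derivative along the $j$-th factor. Unlabelled norms are in $L^2$.

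\begin{lemma}\label{product}
For compactly supported $h$ we have
\begin{equation}\label{split}
\cQ_{g_0}(h)\geq2\|h'\|^2+\sum_{j=1}^2\Big(\|\nabla^{(j)}h_j\|^2-2\|h_j\|^2\Big)+\|\nabla^{(2)}h_1\|^2+\|\nabla^{(1)}h_2\|^2\,,
\end{equation}
and each bracket is nonnegative. On $\Gamma\bs X$ it follows that $\cQ_{g_0}(h)\geq\frac14\|h\|^2$.
\end{lemma}

\begin{proof}
The operator $\mathring{\mathrm{R}}$ acts by $1$ on $h_1$ and $h_2$, by $-1$ on the metric of each factor, and by $0$ on mixed tensors. On a hyperbolic surface, the Bochner formulae give $\|\nabla\alpha\|^2\geq\|\alpha\|^2$ for $1$-forms, and
\begin{equation}\label{quad}
\|\nabla u\|^2-2\|u\|^2=2\|\delta u\|^2
\end{equation}
for traceless symmetric tensors $u$. Applying them along the fibres of the two projections yields \eqref{split} and the sign of the brackets. On $\Gamma\bs X$ the fibres are copies of $\D$, whose spectrum starts at $\frac14$. The bundle containing $h_1$ is trivial and flat along the second factor, so $\|\nabla^{(2)}h_1\|^2\geq\frac14\|h_1\|^2$. The same holds for $h_2$.
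\end{proof}

\begin{remark}\label{robust}
We shall use two elementary facts. First, $\cQ_g(h)\geq\|\nabla h\|^2-C\|h\|^2$ when the curvature is bounded. A positive lower bound in $L^2$ thus gives one in $H^1$, and it survives a change of metric which is $C^2$-small on the support of $h$. Second, if $\zeta_1^2+\zeta_2^2=1$, then
\begin{equation}\label{ims}
\cQ_g(h)=\cQ_g(\zeta_1h)+\cQ_g(\zeta_2h)-\int\big(|\nabla\zeta_1|^2+|\nabla\zeta_2|^2\big)|h|^2\,.
\end{equation}
\end{remark}

The lifts of $\Gamma$ to $Y_d$ form a central extension of $\Gamma$ by $\Z_d$. It splits over any subgroup $\Gamma'$ of index $d$, because the restriction map $H^2(\Gamma;\Z_d)\to H^2(\Gamma';\Z_d)$ vanishes. Thus $Y:=\Gamma'\bs Y_d$ is a complete K\"ahler manifold which finitely covers the orbifold $\Gamma\bs X_d$. We still write $R$ for its compact ramification curve. The normal bundle $N$ of $R$ satisfies $N^d\cong TR$, so it has negative degree.

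\begin{lemma}\label{vanish}
Every $L^2$ harmonic $(0,1)$-form on $Y$ with values in $T^{1,0}Y$ is zero.
\end{lemma}

\begin{proof}
By completeness, the conjugate Hodge dual of such a form is an $L^2$ form $\Theta$ of type $(2,1)$, with values in $\Omega^1_Y$, such that $\db\Theta=0$ and $\db^*\Theta=0$. It suffices to prove that $\Theta$ lies in the $L^2$ closure of $\db C^\infty_c$.
\vskip3pt

\noindent{\it Step 1: reduction to line bundles.} Let $L_1,L_2$ be the pull-backs to $Y$ of the canonical bundles of the two factors of $X$. The holomorphic bundle map $\pi^*:L_1\oplus L_2\to\Omega^1_Y$ is bounded. It is invertible off $R$, with bounded inverse outside any neighborhood of $R$. Its image is generated by $dx$ and $\xi^{d-1}d\xi$. Since $K_Y|_R=K_R\otimes N^{-1}$, the cokernel of
\[
K_Y\otimes(L_1\oplus L_2)\longrightarrow K_Y\otimes\Omega^1_Y
\]
has a filtration with quotients $K_R\otimes N^{-j}$, $2\leq j\leq d$. These have degree greater than $\deg K_R$, so the cokernel has no first cohomology. The displayed map is therefore surjective on $H^1$, and by Dolbeault's theorem $\Theta=\pi^*\Theta'+\db\gamma$ with $\Theta'$ and $\gamma$ smooth.

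Choose $\zeta\in C^\infty_c(Y)$ equal to $1$ near $R$. Then
\begin{equation}\label{reduce}
\Theta-\db(\zeta\gamma)=\pi^*(\Theta_1,\Theta_2)\,,
\end{equation}
where each $\Theta_j$ is a $\db$-closed $(2,1)$-form with values in $L_j$. These forms are smooth, because $(\Theta_1,\Theta_2)=\Theta'$ near $R$. They belong to $L^2$, because the left-hand side of \eqref{reduce} equals $\Theta$ outside a compact set.
\vskip3pt

\noindent{\it Step 2: positivity.} Multiply the hyperbolic metric of $L_1$ by $e^{-t}$. As $0\leq t<1$, the $L^2$ norm is replaced by an equivalent one. At $(0,\sqrt t)\in X$, in the coframe $dx$, $dy/(1-t)$, the new curvature form has matrix
\[
\begin{pmatrix}2+(1-t)^2&(1-t)(2t-1)\\ (1-t)(2t-1)&(1-t)^2\end{pmatrix},
\]
which is positive definite. By invariance, the curvature is semipositive on $Y$ and positive off $R$. The Bochner--Kodaira--Nakano inequality holds on complete K\"ahler manifolds \cite[Chapter VIII]{Dem}. It shows that an $L^2$ harmonic $(2,1)$-form with values in $L_1$ vanishes off $R$, hence everywhere. By the weak Hodge decomposition, $\Theta_1$ lies in the closure of $\db C_c^\infty$. The same applies to $\Theta_2$. Since $\pi^*$ is bounded and holomorphic, \eqref{reduce} gives the conclusion.
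\end{proof}

\begin{proof}[Proof of Theorem \ref{core}, claim (3)]
We recall the Weitzenb\"ock identities of \cite{Koi} (see also \cite[Chapter 12]{Be}). On a K\"ahler manifold with $\Ric=-g$, the operator $P_g$ preserves Hermitian and anti-Hermitian tensors. On the former, viewed as $(1,1)$-forms, it is the Hodge Laplacian plus $2$. On the latter, viewed as $(0,1)$-forms with values in $T^{1,0}$, it is a positive multiple of the Dolbeault Laplacian. Thus $\cQ_{g_d}\geq0$ on $\Gamma\bs X_d$. By Lemma~\ref{vanish}, $P_{g_d}$ has no $L^2$ kernel there.

Suppose that $\|h_i\|=1$ and $\cQ_{g_d}(h_i)\to0$. The sequence is bounded in $H^1$. By the Cauchy--Schwarz inequality for $\cQ_{g_d}$, any weak limit is in the kernel. Hence $h_i\to0$ in $L^2_{\rm loc}$. Use \eqref{ims} with $\zeta_1$ compactly supported and equal to $1$ on a large compact set. By claim (1), Lemma~\ref{product} and Remark~\ref{robust},
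\[
\cQ_{g_d}(h_i)\geq\cQ_{g_d}(\zeta_2h_i)-o(1)\geq c\|\zeta_2h_i\|^2-o(1)=c-o(1)
\]
for some $c>0$, a contradiction.
\end{proof}

\section{Einstein metrics in the regime of distant defects}

We now prove Theorem~\ref{glue}. We first construct the surfaces, then an approximate solution with uniform estimates, and finally the exact solution. Constants may depend on $m$ and $n$, but never on $k$.

\subsection{A sequence of arithmetic surfaces}

Let $q=x_1^2+x_2^2-3x_3^2$ and $\Lambda:=SO(q,\Z)$. This group acts faithfully and discretely on the hyperbolic plane of negative lines, which we identify with $\D$. An element reverses the orientation exactly when it exchanges the two sheets of $\{q=-1\}$. The reflections in the vectors $(0,-1,0)$, $(-1,1,0)$ and $(3,0,1)$ are integral. Their negatives generate the $(2,4,6)$ triangle reflection group inside $\Lambda$. In particular, $\Lambda$ is cocompact and contains a half-turn, whose center we take as the origin of $\D$.

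Let $U=\left(\begin{smallmatrix}7&12\\4&7\end{smallmatrix}\right)$, which preserves $x_2^2-3x_3^2$. For odd $k$, the integer $N_k:=\frac12\tr U^k$ is a multiple of $7$. The principal congruence subgroups $\Lambda(N_k)\subset\Lambda(7)$ are torsion-free by Minkowski's lemma. We denote their orientation-preserving parts by $\Gamma_k\subset\Gamma$, and we set $F_k:=\Gamma_k\bs\D$. Both groups are normal in $\Lambda$.

\begin{lemma}\label{tower}
The surface $F_k$ has an orientation-reversing isometric involution $\tau$ which is a central element of $\Lambda/\Gamma_k$. There are numbers $\ell_k\to\infty$ such that
\[
\mathrm{inj}(F_k)\geq\ell_k/2\,,\qquad\dist(x,\tau x)\geq\ell_k\quad\forall x\in F_k\,.
\]
Moreover, the first nonzero eigenvalue of the Laplacian of $F_k$ is at least $3/16$.
\end{lemma}

\begin{proof}
By the Cayley--Hamilton theorem, $U^{2k}=2N_kU^k-I$. So $1\oplus(-U^{2k})$ belongs to $\Lambda(N_k)$, and it exchanges the sheets. Hence $\Lambda(N_k)/\Gamma_k$ has order two. Being normal in $\Lambda/\Gamma_k$, it is central. We let $\tau$ be its generator.

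Let $\ell_k$ be the least displacement of a nontrivial element of $\Lambda(N_k)$. By cocompactness, the elements of $\Lambda$ with displacement below a given bound fall into finitely many conjugacy classes. A fixed nontrivial class misses the normal subgroup $\Lambda(N_k)$ for $k$ large. So $\ell_k\to\infty$, and the two inequalities hold.

Finally, $\mathrm{Spin}(q)$ is the norm one group of an indefinite quaternion algebra over $\mathbb Q$, and $\Gamma_k$ contains the image of a congruence subgroup. For the quotients of $\D$ by such subgroups, the bound $3/16$ follows from the Jacquet--Langlands correspondence \cite{JL} and Selberg's theorem \cite{Se}. It passes to the surfaces that they cover.
\end{proof}

The group $\Gamma/\Gamma_k$ acts freely and diagonally on $F_k\times F_k$, preserving $D^\pm$. We work on the compact orbifold
\[
\cO_k:=\Gamma\bs(F_k\times F_k)_{m,n}\,.
\]
Let $\cG$ be the finite group of its symmetries generated by the swap and by the diagonal action of $\Lambda$.

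\begin{lemma}\label{bulk}
There is $c>0$ such that $\cQ_{g_0}(h)\geq c\|h\|^2$ for every tensor $h$ on $F_k\times F_k$ which is invariant under the diagonal action of $\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{split} and symmetry, it suffices to estimate the terms containing $h_1$. Write $h_1=u+v$, where $u(x)$ is the mean of $h_1(x,\cdot)$ over the second factor. This decomposition is orthogonal for each of those terms. By Lemma~\ref{tower}, the contribution of $v$ is at least $\frac3{16}\|v\|^2$.

The tensor $u$ is $\Lambda$-invariant, so it lives on the fixed compact orbifold $\Lambda\bs\D$. The kernel of the form \eqref{quad} consists of real parts of holomorphic quadratic differentials. No nonzero one is invariant under a triangle group, since it would descend to the Riemann sphere with at most three simple poles. So the lowest eigenvalue of \eqref{quad} on $\Lambda\bs\D$ is positive, and it bounds the contribution of $u$ from below.
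\end{proof}

\subsection{Approximate solutions and uniform estimates}

By Lemma~\ref{tower}, the tubes $\{\dist(x,y)<\ell_k/2\}$ and $\{\dist(x,\tau y)<\ell_k/2\}$ are embedded and disjoint in $F_k\times F_k$. Their images $T^+$ and $T^-$ in $\cO_k$ are identified with the sets $\{\rho<\ell_k/2\}$ in $\Gamma\bs X_m$ and $\Gamma\bs X_n$, where $\rho$ denotes the function $\dist(x,y)$ of the model. For $T^-$ the identification uses $\mathrm{id}\times\tau$ and reverses the orientation. Since $\tau$ is central in $\Lambda/\Gamma_k$, the group $\cG$ acts on each model as the group generated by $\Lambda$ and the swap.

Fix a cut-off function $\zeta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
\bar g^k:=g_0+\zeta(\rho-\ell_k/4)\,(g_d-g_0)\quad\text{on }T^\pm\,,
\]
with $d=m$ and $d=n$ respectively, and set $\bar g^k:=g_0$ elsewhere. For $k$ large this is a $\cG$-invariant metric on $\cO_k$.

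These metrics have uniformly bounded geometry, in orbifold charts whose groups have order at most $\max(m,n)$. Indeed, the two models are fixed, and $\Gamma\bs(F_k\times F_k)$ covers the fixed manifold $\Gamma\bs\D\times\Gamma\bs\D$. Elliptic estimates, Sobolev embeddings and product estimates therefore hold with uniform constants.

\begin{proposition}\label{approx}
For every $j$ we have $\|\Ric(\bar g^k)+\bar g^k\|_{H^j(\cO_k)}\leq C_je^{-\ell_k/8}$. Moreover, there is $c>0$ such that, for $k$ large, $\cQ_{\bar g^k}(h)\geq c\|h\|^2$ for every $\cG$-invariant $h$.
\end{proposition}

\begin{proof}
The error is supported in the two shells $\{\ell_k/4\leq\rho\leq\ell_k/4+1\}$. Each is a bundle of hyperbolic annuli over $\Gamma\bs\D$, of volume $O(e^{\ell_k/4})$. By Theorem~\ref{core}, claim (1), the error and its derivatives are $O(e^{-\ell_k/4})$ there. This proves the first estimate.

For the second, use \eqref{ims} with functions of $\rho$ such that $\zeta_1=1$ for $\rho\leq\ell_k/8$, $\zeta_1$ is supported in $\{\rho<\ell_k/4\}$, and $|\nabla\zeta_1|+|\nabla\zeta_2|\leq C/\ell_k$. Theorem~\ref{core}, claim (3), applies to $\zeta_1h$. The tensor $\zeta_2h$ is invariant, and on its support $\bar g^k-g_0\to0$ in $C^2$. So Lemma~\ref{bulk} and Remark~\ref{robust} apply to it. Therefore $\cQ_{\bar g^k}(h)\geq(c-C\ell_k^{-2})\|h\|^2$.
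\end{proof}

\subsection{Exact solutions without isotropic phase}

It remains to solve the equation in the Bianchi gauge, as in \cite{And,FP}.

\begin{proof}[Proof of Theorem \ref{glue}]
Write $\bar g=\bar g^k$ and $B_g:=\delta_g+\frac12d\tr_g$, and consider
\[
\mathcal E(h):=\Ric(g)+g+\delta_g^*B_{\bar g}h\,,\qquad g=\bar g+h\,.
\]
This map preserves $\cG$-invariance. With $e:=\mathcal E(0)=\Ric(\bar g)+\bar g$, its linearization is
\[
D\mathcal E(0)h=\tfrac12\big(P_{\bar g}h+e\circ h+h\circ e\big)\,.
\]
By Proposition~\ref{approx}, this self-adjoint elliptic operator is uniformly positive on invariant tensors for $k$ large. It is thus an isomorphism from invariant $H^5$ tensors to invariant $H^3$ tensors, with uniformly bounded inverse. Since $H^3$ is an algebra in dimension four, $\mathcal E:H^5\to H^3$ has uniformly bounded second derivative on a ball of fixed radius. As $\|e\|_{H^3}\to0$, the contraction principle gives an invariant zero $h^k$ of $\mathcal E$ with $\|h^k\|_{H^5}\to0$. It is smooth by elliptic regularity, and $g^k:=\bar g^k+h^k$ satisfies
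\begin{equation}\label{close}
\|g^k-\bar g^k\|_{C^2}\longrightarrow0\,.
\end{equation}

Apply $B_{g^k}$ to the equation $\mathcal E(h^k)=0$. By the Bianchi identity, the $1$-form $\alpha:=B_{\bar g}h^k$ solves $\nabla^*\nabla\alpha-\Ric(\alpha)=0$ for the metric $g^k$. By \eqref{close}, $\Ric(g^k)<0$, so $\alpha=0$ and $g^k$ is Einstein.

On each model, $|W^+|$ is a positive constant. The norm $|W^-|$ is positive and has a positive limit at infinity, by Theorem~\ref{core}. Hence $|W^\pm(\bar g^k)|$ is uniformly bounded below, and so is $|W^\pm(g^k)|$ by \eqref{close}. We finally lift $g^k$ to $(F_k\times F_k)_{m,n}$.
\end{proof}

\section{Topology of the solutions}

In this section we prove Theorem~\ref{main}. We fix $k$ large, and write $F=F_k$ and $b=-\chi(F)$.

\subsection{The surface bundles}

Let $\widehat F\to F$ be the cover associated with $\pi_1(F)\to H_1(F;\Z_{mn})$. The pull-back of every class in $H^1(F;\Z)$ or $H^2(F;\Z)$ is divisible by $mn$. By the K\"unneth formula, so are the classes of the preimages $\widehat D^\pm\subset\widehat F\times\widehat F$ of $D^\pm$. Hence there are cyclic covers of $\widehat F\times\widehat F$, of orders $m$ and $n$, totally ramified along $\widehat D^+$ and $\widehat D^-$ respectively \cite{Hi}.

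We let $M=M_k$ be their fibre product, with the orientation induced from $F\times F$. It is a manifold which covers the orbifold $(F\times F)_{m,n}$, so it inherits the Einstein metric. Let $R^\pm\subset M$ be the preimages of $D^\pm$, and let $p_1,p_2:M\to\widehat F$ be the two projections.

\begin{lemma}\label{bundle}
Both $p_1$ and $p_2$ are surface bundles with connected fibres of genus at least two, and they restrict to covering maps on $R^\pm$. In particular, $M$ is connected and aspherical. If $\kappa$ is the degree of $M\to F\times F$, the Euler characteristic and the signature are
\[
\chi(M)=\kappa b\Big(b+2-\frac1m-\frac1n\Big)\,,\qquad\sigma(M)=\frac{\kappa b}3\Big(\frac1{n^2}-\frac1{m^2}\Big)\,.
\]
Moreover, $R^+\cdot R^+=\chi(R^+)/m$ and $R^-\cdot R^-=-\chi(R^-)/n$.
\end{lemma}

\begin{proof}
Both $(x,\xi)$ and $(y,\xi)$ are coordinates on $Y_d$. So $p_1$ and $p_2$ are submersions whose fibres are transverse to $R^\pm$. Each fibre is a branched cover of $\widehat F$ with group $\Z_m\times\Z_n$. It is connected, because it has branch points of both kinds and their monodromies generate the group.

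The self-intersections of $D^\pm$ are $\pm\chi(F)$, and branching of order $d$ divides the normal Euler number by $d$. This gives the last assertion. The formula for $\chi(M)$ is that of Riemann and Hurwitz. Finally, a cyclic cover of order $d$ of a four-manifold $V$, branched along a surface $D$, has signature $d\,\sigma(V)-\frac{d^2-1}{3d}D\cdot D$ by \cite{Hi}. We apply this twice.
\end{proof}

Orient the base of $p_j$ as $\widehat F$, and its fibres by the other projection. Since the fibres have nonzero Euler characteristic, Thurston's construction \cite{Th} gives a closed $2$-form which is positive on them. Adding a large multiple of the area form of the base, we obtain symplectic forms $\Omega_1$ and $\Omega_2$. Both induce the orientation of $M$. Reversing the orientation of the second factor gives the same construction on $\overline M$, with $(R^+,m)$ and $(R^-,n)$ interchanged.

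\subsection{Euler numbers and complex structures}

We now compare the two symplectic forms along the defects.

\begin{lemma}\label{euler}
In real cohomology, $c_1(\Omega_1)\neq\pm c_1(\Omega_2)$.
\end{lemma}

\begin{proof}
The tangent bundle is the $\Omega_j$-orthogonal sum of the vertical bundle of $p_j$ and a copy of $p_j^*T\widehat F$. Along $R^\pm$, these are isomorphic to the normal and to the tangent bundle. If $R^\pm$ is oriented by $p_j$, Lemma~\ref{bundle} therefore gives
\[
\langle c_1(\Omega_j),R^+\rangle=\Big(1+\frac1m\Big)\chi(R^+)\neq0\,,\qquad
\langle c_1(\Omega_j),R^-\rangle=\Big(1-\frac1n\Big)\chi(R^-)\neq0\,.
\]
The two projections induce the same orientation on $R^+$. They induce opposite orientations on $R^-$, because $\tau$ reverses the orientation. So the two classes take equal nonzero values on $R^+$, and opposite nonzero values on $R^-$.
\end{proof}

\begin{proposition}\label{nocomplex}
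No finite cover of $M$ admits a complex structure.
\end{proposition}

\begin{proof}
Suppose that a connected finite cover $M'$ has one. Since $M$ and $\overline M$ play symmetric roles, we may assume that it induces the orientation of $M$. The surface $M'$ is aspherical, so it is minimal and not rational. By Lemma~\ref{bundle}, $c_1^2=2\chi+3\sigma>0$. The Enriques--Kodaira classification \cite{BHPV} shows that $M'$ is of general type. Also $b_+(M')\geq b_+(F\times F)>1$, since $M'\to F\times F$ has positive degree.

The only Seiberg--Witten basic classes of a minimal surface of general type with $b_+>1$ are $\pm K$ \cite{Mo,Wi}. On the other hand, by Taubes' theorem \cite{Ta}, the first Chern class of any symplectic form inducing the orientation is a basic class. The pull-backs of $c_1(\Omega_1)$ and $c_1(\Omega_2)$ must then agree up to sign. Pull-back to a finite cover is injective on real cohomology, so this contradicts Lemma~\ref{euler}.
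\end{proof}

\subsection{The range of the biaxiality}

By Theorem~\ref{glue}, the functions $\beta^\pm$ are defined on all of $M$. The first step below is the eigenbundle argument of \cite{DMP}.

\begin{proposition}\label{range}
For $k$ large, $\beta^+$ and $\beta^-$ take every value in $[-1,1]$.
\end{proposition}

\begin{proof}
By symmetry we treat $\beta^+$. As $M$ is connected, it suffices to find the values $\pm1$.
\vskip3pt

\noindent{\it Step 1: the value $-1$.} Near $R^+$, the metric $\bar g^k$ is K\"ahler--Einstein for the orientation of $M$. By \eqref{close}, the smallest eigenvalue of $W^+(g^k)$ is simple along $R^+$, and its eigenline is close to the K\"ahler form. The orthogonal plane bundle in $\Lambda^+$ is then isomorphic to the canonical bundle of the model. Its Euler number on $R^+$ is $\pm(1+\frac1m)\chi(R^+)\neq0$. If $\beta^+>-1$ on all of $R^+$, the other two eigenlines would split this bundle into real line bundles. It would be trivial on a finite cover of $R^+$, a contradiction.
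\vskip3pt

\noindent{\it Step 2: the value $1$.} We lift $g^k|_{T^-}$ to the model $X_n$, in whose orientation the relevant tensor is $W^-$. The map $(x,y)\mapsto(-y,-x)$ is the product of the swap and of a half-turn in $\Lambda$. It is therefore an isometry of $g^k$, and also of $g_n$. It fixes the surface $C=\{y=-x\}$.

For $0<s<1$ and for either metric, let $\eta(s)$ be the normalized anti-self-dual part of the tangent plane of $C$ at $(s,-s)$. The isometry fixes $\eta(s)$ and acts by $-1$ on its orthogonal plane in $\Lambda^-$. Hence $\eta(s)$ is an eigenvector of $W^-$. Call its eigenvalue $\mu(s)$.

Consider first $g_n$. The lift $\{\xi^n=2x\}$ of $C$ is normal to $R$ at the origin, so $\eta(s)$ tends to the director of $W^-$ as $s\to0$. By Theorem~\ref{core}, claim (2), $\mu(s_0)$ is the smallest eigenvalue, and is simple, for some small $s_0$. On the other hand, $\varpi_1-\varpi_2$ restricts to zero on $C$. Claim (1) of the same theorem then gives $\mu(s)\to\frac13$ as $s\to1$. So $\mu(s_1)>0$ for some $s_1>s_0$, and $\mu(s_1)$ is not the smallest eigenvalue.

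By \eqref{close}, both properties hold for $g^k$ when $k$ is large. At the last $s\in[s_0,s_1]$ for which $\mu(s)$ is the smallest eigenvalue, it must be multiple. At that point $\beta^+=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Einstein metrics come from Theorem~\ref{glue}. Lemma~\ref{bundle} and the paragraph following it give claims 1) and 2), and show that $\chi(M_k)\to\infty$. Claim 3) is Proposition~\ref{nocomplex}. Claim 4) follows from Theorem~\ref{glue} and Proposition~\ref{range}.
\end{proof}

\section{Biaxial escape near the K\"ahler vacuum}

In this final section we prove Theorem~\ref{det}. We fix a Kodaira fibration $p:S\to B$ \cite{At,Kod}. This is a holomorphic submersion from a compact complex surface with $\sigma(S)>0$, whose base and fibres are connected curves of genus at least two. Choose $\frac1k$-dense finite subsets of $B$ of even cardinality, and let $\phi_k:B_k\to B$ be double covers branched over them. The pull-backs $p_k:S_k\to B_k$ are again submersions. The signature of such a fibration is one third of the square of the relative canonical class, so $\sigma(S_k)=2\sigma(S)>0$.

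\begin{lemma}\label{slow}
For the hyperbolic metrics of $B_k$ and $B$, we have $\sup|d\phi_k|\to0$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence there are lifts $\widetilde\phi_k:\D\to\D$ with $\widetilde\phi_k(0)=0$ and $|\widetilde\phi_k'(0)|\geq c>0$. By the Cauchy estimates, they map a fixed disc biholomorphically onto domains containing another fixed disc. For $k$ large, the latter contains a lift of a branch value. This is impossible, since every preimage of such a point is critical.
\end{proof}

\begin{proposition}\label{pinch}
For $k$ large, $S_k$ has a K\"ahler metric with $\Ric=-g$. As $k\to\infty$, the spectra of both $W^\pm$ converge uniformly to $(-\frac23,\frac13,\frac13)$.
\end{proposition}

\begin{proof}
Cover $S$ by finitely many holomorphic charts $(v,y)$, where $v$ is a coordinate on $B$. Write the hyperbolic area forms of the fibres as $e^{u(v,y)}i\,dy\wedge d\bar y$. The function $u$ is smooth and satisfies $u_{y\bar y}=e^u$. The form $\vartheta:=\ddb u$ is the curvature of the relative canonical bundle, so it is globally defined. Let $\vartheta_k$ be its pull-back to $S_k$, let $\varpi$ be the hyperbolic area form of $B_k$, and put $\omega_k:=\vartheta_k+p_k^*\varpi$.

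Around any point of $S_k$ we use the local parametrization $(x,y)$, where $x\in\D$ uniformizes $B_k$ and vanishes at the given point. By Lemma~\ref{slow}, for $k$ large it is defined on a bidisc of fixed size. There $u(\phi_k(x),y)-u(\phi_k(0),y)\to0$ with all derivatives, uniformly in the chosen point, by the Cauchy estimates. Hence $\omega_k$ is K\"ahler, and it differs from a product of two hyperbolic area forms by $o(1)$ in every $C^j$ norm. It follows that
\[
\omega_k^2=2e^{\psi_k}\,\vartheta_k\wedge p_k^*\varpi\,,\qquad\psi_k\to0\ \text{ in every }C^j\,,
\]
and that the Ricci form of $\omega_k$ is $-\omega_k-\ddb\psi_k$.

The form $\omega_k+\ddb\varphi$ is Einstein if $(\omega_k+\ddb\varphi)^2=e^{\varphi-\psi_k}\omega_k^2$. After taking logarithms, the linearization at $\varphi=0$ is $\varphi\mapsto\tr_{\omega_k}\ddb\varphi-\varphi$. By the maximum principle and the interior Schauder estimates in our parametrizations, its inverse is uniformly bounded from $C^{2,1/2}$ to $C^{4,1/2}$. The contraction principle gives solutions $\varphi_k\to0$ in $C^{4,1/2}$. So the curvature converges to that of the product.
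\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
We may assume that $\varepsilon<\frac13$. Take the metric $g$ of Proposition~\ref{pinch}, with $k$ large, and reverse the orientation of $S_k$. The condition on the spectrum of $W^+$ holds. In particular $\det W^+<0$, and there are no isotropic points.

Suppose that $W^+$ is uniaxial on some open set. Einstein metrics are analytic, so the discriminant of $W^+$ vanishes identically. By a theorem of Derdzi\'nski \cite{Der}, the metric $|W^+|^{2/3}g$ is then K\"ahler, on a double cover at worst. Moreover, its Hamiltonian vector field with potential $|W^+|^{1/3}$ is a Killing field of $g$. As $\Ric(g)<0$, this field is zero by Bochner's theorem. So $|W^+|$ is constant, and $g$ is locally K\"ahler for both orientations. Then $|W^+|=|W^-|$, and the signature formula
\[
12\pi^2\sigma=\int|W^+|^2-|W^-|^2
\]
gives $\sigma(S_k)=0$, a contradiction. Hence the biaxial set is open and dense. The last assertion follows, because the tensor $W^+$ of a conformally K\"ahler metric has a multiple eigenvalue at every point.
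\end{proof}

\end{document}
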